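\documentclass[11pt]{article}

\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}
\theoremstyle{remark}
\newtheorem{observation}[theorem]{Observation}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\rank}{\operatorname{rank}}

\title{Degree-one rigidity and the communication cost of\\ exact remote state preparation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

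\begin{abstract}
\noindent We prove that any pure state in $\C^d$ known to a sender can be prepared at a receiver, exactly and with certainty, using shared entanglement and a message of $\log_2d+O(1)$ bits. This is optimal up to the additive constant, and it refutes the zero-error, worst-case form of Lo's conjecture that the $2\log_2d$ bits of teleportation are necessary. A stable version of the equality analysis for projective packings shows that the additive term is bounded away from zero. The protocol combines an exact resolution of the identity with signed weights and an approximate one with positive weights.
\end{abstract}

\tableofcontents

\section{Introduction}

Remote state preparation is the variant of teleportation in which the sender knows what she is sending. Alice receives a classical description of a unit vector $\psi\in\C^d$, measures her half of an entangled state, and sends one classical message to Bob. After a local operation, Bob must hold the state $\psi$. Teleportation~\cite{teleport} achieves this with $d^2$ possible messages and makes no use of the description, while at least $d$ messages are needed because entanglement alone cannot signal. For some restricted families of states, such as those whose amplitudes have equal moduli, $d$ messages are enough~\cite{Lo,Pati}. Lo~\cite{Lo} conjectured that for arbitrary states the description is of no help, so that two bits per qubit are required.

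The picture is well understood when the protocol may occasionally fail. Bennett, DiVincenzo, Shor, Smolin, Terhal, and Wootters~\cite{BDSSTW} showed that one bit per qubit is then asymptotically sufficient, and Bennett, Hayden, Leung, Shor, and Winter~\cite{BHLSW} attained the same rate with one ebit per qubit. Such a protocol can be made exact by teleporting whenever it fails. This keeps the \emph{expected} message length small, but the worst-case cost is that of teleportation.

For protocols that never fail and whose cost is measured in the worst case, the available results pointed the other way. Leung and Shor~\cite{LS} proved Lo's bound for \emph{oblivious} protocols, in which Bob learns nothing about $\psi$ beyond the copy he receives. Hayashi, Hashimoto, and Horibe~\cite{HHH} removed this assumption for a qubit prepared from one entangled pair of qubits. They left open whether abandoning obliviousness can save communication in higher dimensions. For \emph{real} states, protocols with $d$ messages were found for $d\in\{2,4,8\}$ by Zeng and Zhang~\cite{ZZ}, and recently for all powers of two by Lalonde~\cite{Lalonde}, in a study of quantum colourings of spheres. The latter work also shows that the complex sphere in dimension $d\geq3$ has no quantum $d$-colouring. To our knowledge, no exact protocol for all complex states with fewer than $d^2$ messages was known in any dimension, and no lower bound of the form $(1+\Omega(1))d$ was known for general protocols.

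In this work we determine the cost up to an additive constant. Let $c(d)$ be the least number of messages in an exact protocol for all pure states in $\C^d$, with an arbitrary finite-dimensional shared state.

\begin{theorem}\label{thm:main}
For every $d\geq2$,
\[
(1+10^{-4})\,d\;<\;c(d)\;\leq\;2^{54}\,d .
\]
The upper bound is attained with a maximally entangled state of $O(\log^2d)$ ebits.
\end{theorem}

Thus $s+54$ bits always suffice to prepare a known state of $s$ qubits, and Lo's conjecture is false even for exact protocols with messages of fixed length. We have not optimised either constant.

Our lower bound adapts an idea of Ciardo, Hebbeker, Joubert, Krei\ss, and Mottet~\cite{CHJKM}. They showed that a projective packing attaining Roberson's spectral bound~\cite{Roberson}, viewed as an operator-valued function, lies in the kernel of the dual certificate. For their graphs this kernel consists of functions of degree one, and the resulting operator identities force quantum polymorphisms to be non-contextual. We apply the same principle to protocols. Each message defines a projective packing of the orthogonality graph of $\C^d$, and near-equality in the bound $c(d)\geq d$ forces Alice's measurement to be nearly of degree one in $\psi$. Over the complex numbers this is contradictory, which gives the lower bound.

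The upper bound needs separate tools. We keep Bob's packings of degree one, but Alice weights them by operators that depend on $\psi$ through a matrix inverse and through polynomials of high degree. The construction works equally well for subspaces. As a by-product, it shows that the entangled chromatic number of a graph equals its projective rank up to a constant factor.

Section~\ref{sec:overview} states the intermediate results and explains how they fit together. The later sections contain the proofs.

\section{Overview of results and techniques}\label{sec:overview}

Hilbert spaces are complex and finite-dimensional. We write $\End(H)$ for the operators on $H$, $\preceq$ for the positive semidefinite (PSD) order, and $\|\cdot\|_\infty$ for the operator norm. Throughout, $d\geq2$ and $1\leq r\leq d$ are integers, and $P$ ranges over the rank-$r$ projectors on $\C^d$.

\begin{definition}\label{def:protocol}
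A \emph{$(d,r)$-protocol with $c$ messages} consists of a density operator $\rho$ on a Hilbert space $H$ and quantum channels $\mathcal D_1,\dots,\mathcal D_c\colon\End(H)\to\End(\C^d)$ such that, for every $P$, there are PSD operators $\rho_1(P),\dots,\rho_c(P)$ satisfying
\begin{itemize}
\item[$(i)$] $\sum_i\rho_i(P)=\rho$;
\item[$(ii)$] $\mathcal D_i(\rho_i(P))$ is supported on the range of $P$ for each $i$.
\end{itemize}
We let $c(d,r)$ be the least such $c$, and we set $c(d)=c(d,1)$.
\end{definition}

Here $\rho$ is Bob's half of the shared state, $\rho_i(P)$ is his unnormalised state when Alice sends $i$, and $\mathcal D_i$ is his correction. Every strategy of Alice yields a decomposition as in $(i)$, and every such decomposition can be produced by measuring a purification of $\rho$~\cite{HJW}. For $P=\psi\psi^*$, condition $(ii)$ says that Bob's output is exactly $\psi$ after every message of positive probability.

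\subsection{Projective packings and degree-one rigidity}

A \emph{projective packing} of a graph assigns projectors on a common space to the vertices, so that adjacent vertices receive orthogonal projectors~\cite{Roberson}. A channel cannot map non-orthogonal states to orthogonal ones. Hence, for each $i$, the supports of the operators $\rho_i(P)$ form a projective packing of the graph in which $P$ and $P'$ are adjacent when $PP'=0$.

The role of the spectral bound is played by the following count. Since $\rho_i(P)\preceq\rho$,
\[
1=\sum_i\Tr\bigl(P\,\mathcal D_i(\rho_i(P))\bigr)\leq\sum_i\Tr\bigl(P\,\mathcal D_i(\rho)\bigr),
\]
and averaging over $P$ gives
\begin{equation}\label{eq:packing}
c(d,r)\geq d/r .
\end{equation}

We analyse near-equality in~\eqref{eq:packing} for $r=1$. For a matrix-valued function $F$ on the unit sphere of $\C^d$, let $\|F\|^2=\E\Tr(F(\psi)^*F(\psi))$, where $\psi$ is uniform. The \emph{linear part} of $F$ is its orthogonal projection onto the functions of the form $\sum_a\psi_aF_a$.

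\begin{lemma}\label{lem:rigidity}
Suppose that a $(d,1)$-protocol has $c=(1+\delta^2)d$ messages, where $\delta\geq0$. Then there are Hilbert spaces $H,K$, PSD operators $\sigma\in\End(H)$ and $Z\in\End(K)$, and a measurable family of maps $V(\psi)\colon K\to H$ with $V(\psi)V(\psi)^*=I$, whose linear part $L$ satisfies
\[
\|Z\|^2\leq1+\delta^2,\qquad \|LZ\|\geq1-3\delta,\qquad \|(V-L)Z\|\leq3\delta,\qquad \|VZV^*-\sigma\|\leq4\delta .
\]
\end{lemma}

The map $V$ is the adjoint of a dilation of Alice's measurement. For small $\delta$, the lemma says that $V$ is almost linear while $VZV^*$ is almost constant. In Section~\ref{sec:lower} we show that $LZL^*$ has variance at least $1/3-12\delta$, and we derive a contradiction from this.

\subsection{Decoders and weights}

For the upper bound we use corrections of a special form.

\begin{definition}
A \emph{decoder} on $H$ is an isometry $A\colon\C^d\otimes K\to H$, for some Hilbert space $K$. A \emph{$P$-weight} for $A$ is a Hermitian operator $Y$ on $\C^d\otimes K$ with $(P\otimes I)Y=Y$. A family of decoders $(A_i)$ \emph{represents} $X\in\End(H)$ with weights $(Y_i)$ if $\sum_iA_iY_iA_i^*=X$.
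\end{definition}

Decoders never depend on $P$, whereas weights may depend on $P$ arbitrarily.

\begin{observation}\label{obs:protocol}
Suppose that $c$ decoders on $H$ represent $I$ with PSD $P$-weights, for every $P$. Then $c(d,r)\leq c$, and the shared state can be taken maximally entangled of Schmidt rank $\dim H$. Indeed, let $\rho=I/\dim H$ and $\rho_i(P)=A_iY_iA_i^*/\dim H$, and define
\[
\mathcal D_i(X)=\Tr_{K_i}(A_i^*XA_i)+\Tr\bigl((I-A_iA_i^*)X\bigr)\,I/d .
\]
Then $\mathcal D_i(\rho_i(P))$ is a multiple of $\Tr_{K_i}Y_i$, which is supported on the range of $P$.
\end{observation}

Our main technical result is the following. By~\eqref{eq:packing}, it is optimal up to the constant.

\begin{theorem}\label{thm:subspace}
For all $d$ and $r$ there is a family of at most $2^{54}d/r$ decoders, on a space of dimension $2^{O(\log^2d)}$, that represents $I$ with PSD $P$-weights for every $P$. In particular, $c(d,r)\leq2^{54}d/r$.
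\end{theorem}

For the rest of the paper we fix
\[
\varepsilon=10^{-4},\qquad b=10^5,\qquad n=\left\lceil\frac{1008\,d}{\varepsilon^2r}\right\rceil,\qquad k=\bigl\lceil d\ln(18d/\varepsilon)\bigr\rceil,\qquad T=\C^d\otimes\C^k .
\]
The basic ingredient is a version for subspaces of the randomising maps of Hayden, Leung, Shor, and Winter~\cite{HLSW} and Aubrun~\cite{Aubrun}. Such maps also underlie the protocol of~\cite{BHLSW}.

\begin{lemma}\label{lem:frame}
There are unitaries $(U_i)_{i\in\Z_n}$ on $T$ such that, for every $P$, the operator
\[
\Psi(P)=\frac d{rn}\sum_{i\in\Z_n}U_i(P\otimes I)U_i^*
\]
satisfies $\|\Psi(P)-I\|_\infty\leq\varepsilon/2$.
\end{lemma}

\subsection{Exactness and positivity, one at a time}

Theorem~\ref{thm:subspace} asks for a representation that is both exact and positive. We obtain each property separately with $O(n)$ decoders.

\begin{proposition}\label{prop:signed}
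There are $7n$ decoders on $H_1=\C^n\otimes T$ that, for every $P$, represent $I$ with $P$-weights of operator norm at most $2d^2k$. The weights need not be PSD.
\end{proposition}

The decoders here come in groups that agree outside one block of $H_1$. Differences within a group produce any traceless Hermitian operator on that block, and this cancels the error $\Psi(P)-I$.

\begin{proposition}\label{prop:positive}
Let $m\geq1$ and $N=bm$. There are $bn$ decoders on $H_2=\C^m\otimes T^{\otimes N}$ that, for every $P$, represent an operator $I-E(P)$ with PSD $P$-weights, where $0\preceq E(P)\preceq50^{-N}I$.
\end{proposition}

The number of decoders does not depend on the accuracy. We call the $N$ copies of $T$ \emph{ports}, as in~\cite{IH}. Lemma~\ref{lem:frame} lets Alice succeed on any given port with probability at least $1-\varepsilon$. The familiar way of reducing the failure probability is to name a successful port~\cite{BDSSTW}, but this multiplies the number of messages by $N$. Instead, Alice names one of $b$ bases of $\C^m$, and Bob selects the port by measuring in that basis. The $N$ basis vectors form a harmonic frame, and the failed ports act as erasures, which we repair by reweighting the other vectors.

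The two propositions are merged on $H_1\otimes H_2$. There, the signed representation only has to supply the tiny operator $I\otimes E(P)$, so its negative weights are absorbed by a small positive offset. This is done in Section~\ref{sec:merge}.

\subsection{Zero-error coding}

Let $G$ be a finite graph. Its \emph{projective rank} $\xi_f(G)$ is the infimum of $d/r$ over projective packings by rank-$r$ projectors on $\C^d$. Its \emph{projective packing number} $\alpha_p(G)$ is the supremum of the value $\sum_x\rank(R_x)/d$ over all projective packings $(R_x)$ on spaces $\C^d$~\cite{Roberson,MR}.

The \emph{entangled chromatic number} $\chi^*(G)$ is the least $c$ for which there are a density operator $\rho$ and PSD operators $\rho_i^x$, $i\in[c]$, with $\sum_i\rho_i^x=\rho$ for each vertex $x$ and $\rho_i^x\rho_i^y=0$ for adjacent $x,y$~\cite{BBLPS}. Similarly, $\alpha^*(G)$ is the largest $M$ for which there are a density operator $\rho$ and PSD operators $\tau_x^a$, $a\in[M]$, with $\sum_x\tau_x^a=\rho$ for each $a$ and $\tau_x^a\tau_y^{a'}=0$ whenever $a\neq a'$ and $x,y$ are equal or adjacent. The \emph{entanglement-assisted Shannon capacity} is $\Theta^*(G)=\sup_s\alpha^*(G^{\boxtimes s})^{1/s}$, where $\boxtimes$ is the strong product~\cite{CLMW,BBLPS}.

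\begin{corollary}\label{cor:graphs}
Every finite graph $G$ satisfies $\xi_f(G)\leq\chi^*(G)\leq2^{54}\xi_f(G)$ and $\alpha_p(G)\leq\Theta^*(G)$.
\end{corollary}

\subsection{Outlook}

Theorem~\ref{thm:main} fixes the order of $c(d)$, but our protocol improves on teleportation only in very large dimension. It also uses more entanglement than teleportation. In particular, we do not decide the restricted version of the question of~\cite{HHH} in which the shared state must have Schmidt rank $d$.

\begin{question}
Does $c(d)/d$ converge? How many messages are needed if the shared state has only $(1+o(1))\log_2d$ ebits?
\end{question}

\section*{AI statement}
The results and the text of this paper were produced by an AI system. The account of earlier work is partly from memory. The proofs use only textbook facts and do not depend on that account.

\section{Preliminaries on operator-valued polynomials}

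We write $[s]=\{1,\dots,s\}$, and $e_j$ denotes a standard basis vector. For matrix-valued functions on the unit sphere of $\C^d$, let $\langle F,G\rangle=\E\Tr(F^*G)$. A fixed matrix is regarded as a constant function, so that $\|\cdot\|$ is its Frobenius norm. The moments of the uniform measure are
\[
\E\bigl[\psi_{a_1}\cdots\psi_{a_s}\bar\psi_{a'_1}\cdots\bar\psi_{a'_s}\bigr]
=\frac{1}{d(d+1)\cdots(d+s-1)}\sum_{\pi\in S_s}\prod_{t\in[s]}\delta_{a_t,a'_{\pi(t)}} .
\]

\begin{lemma}\label{lem:moments}
If $F=\sum_{a,e}\bar\psi_a\psi_eF_{ae}$, then
\begin{equation}\label{eq:second}
(d+1)\,\|F-\E F\|^2=\frac1d\sum_{a,e}\|F_{ae}\|^2-\|\E F\|^2 .
\end{equation}
If $G=\sum_{a,e,f}\bar\psi_a\psi_e\bar\psi_fG_{aef}$, then
\begin{equation}\label{eq:third}
d^3\|G\|^2\leq2\sum_{a,e,f}\|G_{aef}\|^2+\sum_f\Bigl\|\sum_a(G_{aaf}+G_{faa})\Bigr\|^2 .
\end{equation}
\end{lemma}

\begin{proof}
We have $\E F=\frac1d\sum_aF_{aa}$, and the case $s=2$ gives $d(d+1)\|F\|^2=d^2\|\E F\|^2+\sum_{a,e}\|F_{ae}\|^2$. Together with $\|F\|^2=\|\E F\|^2+\|F-\E F\|^2$, this yields~\eqref{eq:second}.

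For~\eqref{eq:third}, expand $d(d+1)(d+2)\|G\|^2$ using the case $s=3$. The two permutations matching the two middle indices contribute $\sum\langle G_{aef},G_{aef}+G_{fea}\rangle\leq2\sum\|G_{aef}\|^2$. The other four add up to the last term of~\eqref{eq:third}.
\end{proof}

Suppose that $\|V(\psi)\|_\infty\leq1$ for all $\psi$, and let $L=\sum_a\psi_aL_a$ be the linear part of $V$. For fixed vectors $x$ and $y$, the functions $Lx$ and $L^*y$ are orthogonal projections of $Vx$ and $V^*y$. By Bessel's inequality,
\begin{equation}\label{eq:bessel}
\E L^*L=\frac1d\sum_aL_a^*L_a\preceq I,\qquad \E LL^*=\frac1d\sum_aL_aL_a^*\preceq I .
\end{equation}

\section{Near-equality in the packing bound}\label{sec:lower}

In this section we prove the lower bound in Theorem~\ref{thm:main}. We first bound several squared distances by the slack in~\eqref{eq:packing}. This replaces the complementary slackness step of~\cite{CHJKM}.

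\subsection{Forcing degree one}

\begin{proof}[Proof of Lemma~\ref{lem:rigidity}]
Restricting $H$ to the support of $\rho$, we may assume that $\sigma=\rho^{1/2}$ is invertible. For each $\psi$, the admissible tuples $(\rho_i(\psi\psi^*))_i$ form a compact convex set. We choose the tuple of least norm, which is a semialgebraic, hence measurable, function of $\psi$. From now on we omit the argument $\psi$.

Let $W_i\colon H\to\C^d\otimes K_i$ be a Stinespring isometry for $\mathcal D_i$. The first marginal of $W_i\rho_iW_i^*$ is a multiple of $\psi\psi^*$, so $W_i\rho_iW_i^*=\psi\psi^*\otimes Y_i$ for some $Y_i\succeq0$. Put $K=\bigoplus_iK_i$ and
\[
X_i=W_i^*(\psi\otimes I)\colon K_i\to H,\qquad X=[X_1\ \cdots\ X_c]\colon K\to H,\qquad Y=\bigoplus_iY_i .
\]
Then $X$ is linear in $\psi$, and
\[
XYX^*=\rho,\qquad\Tr Y=1,\qquad\E XX^*=\frac cd\,I,\qquad\|\sigma X\|^2=1+\delta^2 .
\]
Define
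\[
V=\sigma^{-1}XY^{1/2},\qquad Q=\bigoplus_iX_i^*\sigma X_i,\qquad Z=\E Q .
\]
Clearly $VV^*=I$. The square root is operator monotone, so $\rho_i^{1/2}\preceq\sigma$. Since $W_i\rho_i^{1/2}W_i^*=\psi\psi^*\otimes Y_i^{1/2}$, we get $Y_i^{1/2}=X_i^*\rho_i^{1/2}X_i\preceq X_i^*\sigma X_i$. Therefore
\begin{equation}\label{eq:overlap}
\langle Q,Y^{1/2}\rangle\geq\E\Tr Y=1,\qquad\text{and so}\qquad\|Q-Y^{1/2}\|^2\leq\|Q\|^2-1 .
\end{equation}
Write $Q=\sum\bar\psi_a\psi_eQ_{ae}$, where $Q_{ae}$ is the direct sum of the $(a,e)$-blocks of the operators $W_i\sigma W_i^*$. Then $\sum_{a,e}\|Q_{ae}\|^2=c\Tr\rho=c$. By~\eqref{eq:second} and $\|Q\|^2=\|Z\|^2+\|Q-Z\|^2$,
\[
\|Q\|^2+d\,\|Q-Z\|^2=1+\delta^2 .
\]
In particular, $\|Z\|^2\leq1+\delta^2$. Substituting in~\eqref{eq:overlap}, we find
\[
\|Q-Y^{1/2}\|^2+d\,\|Q-Z\|^2\leq\delta^2,\qquad\text{whence}\qquad\|Y^{1/2}-Z\|\leq2\delta .
\]

Next we compare $\sigma V=XY^{1/2}$ and $VY^{1/2}$ with the linear function $\sigma X$. Both have norm at most $1$. As $Y$ is block diagonal, $\langle\sigma X,\sigma V\rangle=\langle Q,Y^{1/2}\rangle\geq1$. Also, $\langle\sigma X,VY^{1/2}\rangle=\E\Tr(X^*XY)=1$. Expanding the squares gives
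\[
\|\sigma X-\sigma V\|\leq\delta,\qquad\|\sigma X-VY^{1/2}\|\leq\delta .
\]
Since $\|V\|_\infty=1$, it follows that $\|VZ-\sigma X\|\leq3\delta$ and $\|VZ-\sigma V\|\leq4\delta$. Multiplying the latter difference by $V^*$ on the right yields $\|VZV^*-\sigma\|\leq4\delta$.

Finally, $LZ$ is the linear part of $VZ$, and $\sigma X$ is linear. Hence both $\|VZ-LZ\|$ and $\|LZ-\sigma X\|$ are at most $3\delta$, and $\|LZ\|\geq\|\sigma X\|-3\delta\geq1-3\delta$.
\end{proof}

\subsection{Degree one is contradictory}

\begin{proof}[Proof of the lower bound in Theorem~\ref{thm:main}]
By~\eqref{eq:packing}, we can write $c(d)=(1+\delta^2)d$ with $\delta\geq0$. Suppose that $\delta\leq10^{-2}$, and take $V,L,Z,\sigma$ from Lemma~\ref{lem:rigidity}. Set $B=LZL^*$ and $h=B-\E B$. We estimate $\|h\|^2$ in two ways.

For a fixed matrix $C$, the inequalities~\eqref{eq:bessel} give $|\langle C,B\rangle|=|\langle CL,LZ\rangle|\leq\|C\|\|Z\|$. Thus $\|\E B\|\leq\|Z\|$. Let $\Gamma=\E L^*L$ and $\gamma=\Tr(\Gamma Z\Gamma Z)$. Since $\sum_{a,e}\|L_eZL_a^*\|^2=d^2\gamma$, identity~\eqref{eq:second} reads
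\[
(d+1)\|h\|^2=d\gamma-\|\E B\|^2 .
\]
From $0\preceq\Gamma\preceq I$ we get $\gamma\leq\|Z\|^2$, so $\|h\|\leq\|Z\|$. From $\Tr((I-\Gamma)Z(I-\Gamma)Z)\geq0$ we get
\[
\gamma\geq2\|LZ\|^2-\|Z\|^2\geq2(1-3\delta)^2-(1+\delta^2)\geq1-12\delta .
\]
Consequently,
\begin{equation}\label{eq:variance}
\|h\|^2\geq\frac{d(1-12\delta)-1-\delta^2}{d+1}\geq\frac13-12\delta>0.21 .
\end{equation}

For the other estimate, apply~\eqref{eq:third} to $L^*B$, whose coefficients are $G_{aef}=L_a^*L_eZL_f^*$. We have $\sum_aG_{aaf}=d\,\Gamma ZL_f^*$ and $\sum_aG_{faa}=d\,L_f^*\,\E B$. By~\eqref{eq:bessel}, each of
\[
\sum_{a,e,f}\|G_{aef}\|^2,\qquad\sum_f\Bigl\|\sum_aG_{aaf}\Bigr\|^2,\qquad\sum_f\Bigl\|\sum_aG_{faa}\Bigr\|^2
\]
is at most $d^3\|Z\|^2$. Hence $\|L^*B\|^2\leq6\|Z\|^2$. As $\|L^*\,\E B\|\leq\|Z\|$, we obtain $\|L^*h\|\leq(\sqrt6+1)\|Z\|$. Now $h$ is orthogonal to all constant functions, and
\[
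B-\sigma=LZ(L-V)^*+(L-V)ZV^*+(VZV^*-\sigma).
\]
Therefore
\[
\|h\|^2=\langle h,B-\sigma\rangle\leq3\delta\|L^*h\|+7\delta\|h\|\leq18\delta\|Z\|<0.19,
\]
which contradicts~\eqref{eq:variance}.
\end{proof}

\section{The protocol}

We now prove Theorem~\ref{thm:subspace}. The first step is a standard concentration argument, included for completeness.

\subsection{A randomising family for subspaces}

\begin{proof}[Proof of Lemma~\ref{lem:frame}]
Put $\alpha=\varepsilon/6$, so that $n\geq28d/(\alpha^2r)$ and $k\geq d\ln(3d/\alpha)$. Choose the $U_i$ independently from the Haar measure. Fix $P$ and a unit vector $x\in T$, and let $\xi_i=\|(P\otimes I)U_i^*x\|^2$.

Let $g$ be an independent standard complex Gaussian vector in $T$. Then $\|g\|^2\xi_i$ is distributed as $\|(P\otimes I)g\|^2$, a sum of $rk$ independent exponential variables of mean $1$. As $\E\|g\|^2=dk$, Jensen's inequality gives, for $|\theta|\leq1/2$,
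\[
\E e^{\theta dk\xi_i}\leq(1-\theta)^{-rk}\leq e^{rk(\theta+\theta^2)} .
\]
We have $x^*\Psi(P)x=(rkn)^{-1}\sum_idk\xi_i$, so Markov's inequality with $\theta=\pm\alpha/2$ yields
\[
\Pr\bigl(|x^*\Psi(P)x-1|>\alpha\bigr)\leq2e^{-rkn\alpha^2/4}\leq2e^{-7dk} .
\]
By the volume bound, the unit sphere of $T$ has a $\frac14$-net of size at most $9^{2dk}$. Likewise, the rank-$r$ projectors have an $(\alpha/d)$-net in operator norm of size at most $(3d/\alpha)^{d^2}\leq e^{dk}$. Since $2\cdot9^{2dk}e^{dk}e^{-7dk}<1$, some choice of the $U_i$ has deviation at most $\alpha$ at all pairs of net points. For this choice, $\|\Psi(P)-I\|_\infty\leq2\alpha$ for every $P$ in the second net. Finally, $\|\Psi(P)-\Psi(P')\|_\infty\leq d\|P-P'\|_\infty$, so $\|\Psi(P)-I\|_\infty\leq3\alpha=\varepsilon/2$ for all $P$.
\end{proof}

\subsection{An exact representation with signed weights}

\begin{proof}[Proof of Proposition~\ref{prop:signed}]
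Let $\omega$ be a primitive $n$-th root of unity. For $l\in\Z_n$, define
\[
V_l\colon T\otimes\C^n\to T,\qquad V_l(x\otimes e_i)=n^{-1/2}\omega^{li}U_ix .
\]
Orthogonality of characters gives $\sum_lV_l^*V_l=I$. We regard $T\otimes\C^n$ as $\C^d\otimes K$, with $K=\C^k\otimes\C^n$. Let $W_0=I$, and let $W_1$ and $W_2$ be the cyclic shift and the clock matrix of order $dk$ on $T$. For $j\in\Z_n$, $a\in\{0,1,2\}$, and either sign, set
\[
A_{j,a,\pm}=\pm\,e_j\otimes W_aV_0+G_j,\qquad\text{where}\qquad G_j=\sum_{l\neq0}e_{j+l}\otimes V_l .
\]
The summands map into distinct blocks of $H_1=\C^n\otimes T$, so these $6n$ maps are isometries. The remaining $n$ decoders are $A'_i(x\otimes y)=y\otimes U_ix$, for $i\in\Z_n$, $x\in T$, and $y\in\C^n$.

Fix $P$, and write $\widehat P=P\otimes I_K$ and $\Psi=\Psi(P)$. With weights $\frac d{rn}\widehat P$, which have norm at most $1$, the decoders $A'_i$ represent $I\otimes\Psi$. It remains to represent $I\otimes(I-\Psi)$ by the other decoders.

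We have $V_0\widehat PV_0^*=\frac rd\Psi\succeq\frac1{2d}I$. Hence $R=\widehat PV_0^*(V_0\widehat PV_0^*)^{-1}$ satisfies
\[
V_0R=I,\qquad\widehat PR=R,\qquad\|R\|_\infty^2=\|(V_0\widehat PV_0^*)^{-1}\|_\infty\leq2d .
\]
For a Hermitian $F\in\End(T)$, the operator $Y=\frac12RFR^*$ is therefore a $P$-weight of norm at most $d\|F\|_\infty$. Summing over the two signs cancels the cross terms:
\[
\sum_\pm A_{j,a,\pm}YA_{j,a,\pm}^*=e_je_j^*\otimes W_aFW_a^*+2G_jYG_j^* .
\]
The last term does not depend on $a$. Thus, for $a\in\{1,2\}$,
\begin{equation}\label{eq:difference}
\sum_{j\in\Z_n}\sum_\pm\bigl(A_{j,0,\pm}YA_{j,0,\pm}^*-A_{j,a,\pm}YA_{j,a,\pm}^*\bigr)=I\otimes(F-W_aFW_a^*).
\end{equation}

Let $X_0=I-\Psi$. It is traceless, because $\Tr\Psi=dk$. For $a=1,2$, define
\[
X_a=\frac1{dk}\sum_{s=0}^{dk-1}W_a^sX_{a-1}W_a^{-s},\qquad
F_a=\frac1{dk}\sum_{s=0}^{dk-1}\sum_{t=0}^{s-1}W_a^tX_{a-1}W_a^{-t} .
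\]
Telescoping gives $F_a-W_aF_aW_a^*=X_{a-1}-X_a$, and $\|F_a\|_\infty\leq dk\|X_0\|_\infty\leq dk$. The matrix $X_1$ is traceless with constant diagonal, and $X_2$ is its diagonal part, so $X_2=0$. Adding the identities~\eqref{eq:difference} for $(a,F)=(1,F_1)$ and $(a,F)=(2,F_2)$, we represent $I\otimes X_0$ with $P$-weights of norm at most $2d^2k$.
\end{proof}

\subsection{Erasures in a harmonic frame}

Let $m\geq1$ and $N=bm$, and put $\zeta=\exp(2\pi\sqrt{-1}/N)$. For $j\in\Z_N$, define
\[
v_j=m^{-1/2}\bigl(1,\zeta^j,\dots,\zeta^{(m-1)j}\bigr)^\top\in\C^m .
\]
For each residue $t$ modulo $b$, the vectors $v_j$ with $j\equiv t$ form an orthonormal basis. In particular, $\sum_jv_jv_j^*=bI$. Frames of this kind are a classical protection against erasures~\cite{GKK}. We need a weighted statement about the projectors $v_jv_j^*$.

Given $S\subseteq\Z_N$, call a cyclic interval $J\subsetneq\Z_N$ \emph{balanced} if exactly half of its elements lie in $S$, and let
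\[
\beta_j(S)=\sum_{J\ni j,\ J\text{ balanced}}200^{|J|/2} .
\]

\begin{lemma}\label{lem:erasure}
For every $S\subseteq\Z_N$ with $|S|<N/2$, there is $z^S\in\R^{\Z_N}$ such that
\[
\sum_jz_j^Sv_jv_j^*=bI,\qquad z_j^S=0\quad(j\in S),\qquad z_j^S\geq\tfrac34-2\beta_j(S)\quad(j\notin S).
\]
\end{lemma}

The proof is dual to a sampling inequality. It combines a Bernstein inequality with local polynomial approximation, as in Kovrijkine's treatment of the Logvinenko--Sereda theorem~\cite{Kovrijkine}. Let $\mathcal P$ be the space of real-valued functions on $\Z_N$ of the form $g(j)=\sum_{|s|<m}g_s\zeta^{sj}$. Write $\Delta g(j)=g(j+1)-g(j)$, and let $|\cdot|_1$ and $|\cdot|_2$ be the unnormalised $\ell^1$ and $\ell^2$ norms.

\begin{lemma}\label{lem:bernstein}
For $g\in\mathcal P$ and $\ell\geq1$, we have $|\Delta^\ell g|_1\leq(38/b)^\ell|g|_1$.
\end{lemma}

\begin{proof}
Let $D_1(j)=\sum_{s=0}^{m-1}\zeta^{sj}$, $D_2(j)=\sum_{|s|<2m}\zeta^{sj}$, and $\kappa=D_1D_2/(Nm)$. Since $N\geq4m$, each frequency $s$ with $|s|<m$ has coefficient $1/N$ in $\kappa$. Thus $g=g*\kappa$, and $|\Delta g|_1\leq|\Delta\kappa|_1|g|_1$. Parseval's identity gives
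\[
|D_1|_2=\sqrt{Nm},\qquad|D_2|_2\leq2\sqrt{Nm},\qquad|\Delta D_1|_2\leq\tfrac{2\pi}b|D_1|_2,\qquad|\Delta D_2|_2\leq\tfrac{4\pi}b|D_2|_2 .
\]
By the product rule for $\Delta$ and the Cauchy--Schwarz inequality, $|\Delta\kappa|_1\leq12\pi/b\leq38/b$. As $\Delta$ preserves $\mathcal P$, we can iterate.
\end{proof}

\begin{lemma}\label{lem:local}
Let $J=\{0,\dots,2\ell-1\}$, let $J'\subseteq J$ have size $\ell\geq1$, and let $g\colon J\to\R$. Then
\[
\sum_{s\in J\setminus J'}|g(s)|\leq200^\ell\Bigl(\sum_{j\in J'}|g(j)|+\sum_{j=0}^{\ell-1}|\Delta^\ell g(j)|\Bigr).
\]
\end{lemma}

\begin{proof}
Denote the two sums on the right by $\Sigma_1$ and $\Sigma_2$. Let $p$ be the polynomial of degree less than $\ell$ that agrees with $g$ on $\{0,\dots,\ell-1\}$. Summing $\Delta^\ell(g-p)=\Delta^\ell g$ a total of $\ell$ times gives
\[
g(s)-p(s)=\sum_{j=0}^{s-\ell}\binom{s-j-1}{\ell-1}\Delta^\ell g(j),
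\]
so $|g-p|\leq4^\ell\Sigma_2$ on $J$. Now interpolate $p$ from its values on $J'$. If $a\in J'$ has exactly $t$ smaller elements in $J'$, then its Lagrange polynomial satisfies, for $s\in J$,
\[
\prod_{a'\in J'\setminus\{a\}}\frac{|s-a'|}{|a-a'|}\leq\frac{(2\ell)^{\ell-1}}{t!\,(\ell-1-t)!}\leq\frac{(4\ell)^{\ell-1}}{(\ell-1)!}\leq11^\ell .
\]
Therefore $|g(s)|\leq4^\ell\Sigma_2+11^\ell(\Sigma_1+\ell4^\ell\Sigma_2)$. Sum this over the $\ell$ points of $J\setminus J'$, and use $2\ell^2\cdot44^\ell\leq200^\ell$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:erasure}]
We first cover $S$ by pairwise disjoint balanced intervals. Give the elements of $S$ the value $+1$ and all other elements the value $-1$. The total is negative. Cut the cycle just after a position at which the partial sums over $1,\dots,N$ are minimal. In the resulting linear order, every suffix has nonpositive sum. Scan this order from the left and, at each element of $S$ not yet covered, take the shortest interval that starts there and has sum zero. Such an interval exists because the running sum starts at $1$, moves in unit steps, and ends at a nonpositive value. Its length is at most $2|S|<N$.

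Let $g\in\mathcal P$, and apply Lemma~\ref{lem:local} to each of these intervals $J$, with $J'=J\setminus S$. By disjointness and Lemma~\ref{lem:bernstein},
\[
\sum_{s\in S}|g(s)|\leq\sum_{j\notin S}\beta_j(S)|g(j)|+\sum_{\ell\geq1}200^\ell|\Delta^\ell g|_1
\leq\sum_{j\notin S}\beta_j(S)|g(j)|+\tfrac15|g|_1,
\]
where we used $200\cdot38/b=0.076$. Moving the contribution of $S$ to $|g|_1$ to the left, we obtain
\[
\sum_{s\in S}|g(s)|\leq\sum_{j\notin S}\bigl(\tfrac14+2\beta_j(S)\bigr)|g(j)| .
\]
The right-hand side is a seminorm on $\R^{\Z_N}$. By the Hahn--Banach theorem, the functional $g\mapsto\sum_{s\in S}g(s)$ on $\mathcal P$ extends to a functional $g\mapsto\sum_jw_jg(j)$ on $\R^{\Z_N}$ dominated by this seminorm. Hence $w_j=0$ for $j\in S$, and $|w_j|\leq\frac14+2\beta_j(S)$ for $j\notin S$.

Set $z^S=\mathbf1-\mathbf1_S+w$. This vector vanishes on $S$ and satisfies the required lower bound. Moreover, $z^S-\mathbf1$ annihilates $\mathcal P$. The real and imaginary parts of each entry of $v_jv_j^*$, as functions of $j$, belong to $\mathcal P$. Thus $\sum_jz^S_jv_jv_j^*=\sum_jv_jv_j^*=bI$.
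\end{proof}

\subsection{An approximate representation with positive weights}

The vectors $z^S$ may have negative entries. These disappear once we average over the erasure pattern.

\begin{proof}[Proof of Proposition~\ref{prop:positive}]
Index the ports of $H_2=\C^m\otimes T^{\otimes N}$ by $\Z_N$. For $t\in\Z_b$ and $i\in\Z_n$, define a unitary
\[
A_{t,i}\colon T\otimes\C^m\otimes T^{\otimes(N-1)}\to H_2
\]
as follows. For each $j\equiv t\pmod b$, it sends $x\otimes v_j\otimes y$ to the vector that has $v_j$ in the factor $\C^m$, $U_ix$ in port $j$, and $y$ in the other ports, taken in a fixed order. Since the first factor is $T=\C^d\otimes\C^k$, these $bn$ maps are decoders.

Fix $P$. Let $\lambda=\frac d{rn(1+\varepsilon/2)}$ and $q=\lambda\sum_iU_i(P\otimes I)U_i^*$. By Lemma~\ref{lem:frame}, $(1-\varepsilon)I\preceq q\preceq I$. Let $q_s$ denote $q$ acting on port $s$; these operators commute. For $j\in\Z_N$, define an operator on the ports other than $j$ by
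\[
y_j=\frac1b\sum_{\substack{S\not\ni j\\|S|<N/2}}z_j^S\prod_{s\in S}(I-q_s)\prod_{s\notin S\cup\{j\}}q_s .
\]
We claim that $y_j\succeq0$. On a joint eigenvector of the $q_s$ with eigenvalues $x_s$, the operator $by_j$ acts as the expectation of $z_j^S\mathbf1_{|S|<N/2}$. Here the random set $S$ omits $j$ and contains each $s\neq j$ independently with probability $1-x_s\leq\varepsilon$. For any random set with independent inclusion probabilities at most $\varepsilon$, union bounds give
\begin{gather}
\Pr(|S|\geq N/2)\leq2^N\varepsilon^{N/2}=50^{-N},\label{eq:tail}\\
\E\beta_j(S)\leq\sum_{\ell\geq1}2\ell\binom{2\ell}{\ell}\varepsilon^\ell200^\ell\leq\sum_{\ell\geq1}(1600\varepsilon)^\ell<\frac15 .\notag
\end{gather}
By Lemma~\ref{lem:erasure}, the expectation in question is at least $\frac34(1-50^{-N})-\frac25>0$. This proves the claim.

It follows that
\[
Y_{t,i}=\lambda\,(P\otimes I_{\C^k})\otimes\sum_{j\equiv t}v_jv_j^*\otimes y_j
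\]
is a PSD $P$-weight for $A_{t,i}$. Put $\Pi_S=\prod_{s\in S}(I-q_s)\prod_{s\notin S}q_s$, so that $\Pi_S\succeq0$ and $\sum_S\Pi_S=I$. Since $z^S$ vanishes on $S$, Lemma~\ref{lem:erasure} gives
\[
\sum_{t,i}A_{t,i}Y_{t,i}A_{t,i}^*
=\sum_{j\in\Z_N}v_jv_j^*\otimes q_jy_j
=\sum_{|S|<N/2}\Bigl(\frac1b\sum_jz_j^Sv_jv_j^*\Bigr)\otimes\Pi_S
=I-E(P),
\]
where $E(P)=I\otimes\sum_{|S|\geq N/2}\Pi_S$. Each eigenvalue of $E(P)$ is a probability of the form~\eqref{eq:tail}, so $0\preceq E(P)\preceq50^{-N}I$.
\end{proof}

\subsection{Proving Theorem~\ref{thm:subspace}}\label{sec:merge}

\begin{proof}[Proof of Theorem~\ref{thm:subspace}]
Put $\mu=2d^2k$. Let $m$ be the least positive integer such that $N=bm$ satisfies $50^{-N}\leq1/(1+7n\mu)$. Let $(A_i)$ be the decoders on $H_1$ from Proposition~\ref{prop:signed}, and let $(A'_j)$ be the decoders on $H_2$ from Proposition~\ref{prop:positive}. On $H=H_1\otimes H_2$ we use the decoders $A_i\otimes I$ and $I\otimes A'_j$, with the tensor factors of their domains reordered so that $\C^d$ comes first.

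Fix $P$. Let $Y_i$ and $Y'_j$ be the weights supplied by the two propositions, and write $E=E(P)$. Let $\widehat P=P\otimes I$ on the common domain of the $A_i$, and set
\[
B=\frac1{7n}\sum_iA_i\widehat PA_i^*,\qquad\text{so that}\qquad0\preceq B\preceq I .
\]
Assign to $A_i\otimes I$ and $I\otimes A'_j$, respectively, the $P$-weights
\[
\frac1{7n}\,\widehat P\otimes(I-E)+Y_i\otimes E\qquad\text{and}\qquad(I-B)\otimes Y'_j .
\]
The second is PSD. Since $Y_i\succeq-\mu\widehat P$ and $E\succeq0$, the first is at least $\frac1{7n}\widehat P\otimes\bigl(I-(1+7n\mu)E\bigr)$, which is PSD by the choice of $N$. The represented operator is
\[
B\otimes(I-E)+I\otimes E+(I-B)\otimes(I-E)=I .
\]

The number of decoders is $(b+7)n\leq(10^5+7)\cdot1.01\cdot10^{11}\,d/r<2^{54}d/r$. Finally, $n=O(d)$, $dk=O(d^2\log d)$, and $N=O(\log d)$, so $\dim H=nm(dk)^{N+1}=2^{O(\log^2d)}$.
\end{proof}

Taking $r=1$ and applying Observation~\ref{obs:protocol} completes the proof of Theorem~\ref{thm:main}.

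\section{Consequences for zero-error coding}

\begin{proof}[Proof of Corollary~\ref{cor:graphs}]
Let $(P_x)$ be a projective packing of $G$ by rank-$r$ projectors on $\C^d$. After doubling $d$ and $r$ if necessary, we have $d\geq2$. Take the decoders and weights of Theorem~\ref{thm:subspace}, and set $\rho_i^x=A_iY_i(P_x)A_i^*/\dim H$. These operators sum to $I/\dim H$ for each $x$. For adjacent $x,y$ we have $Y_i(P_x)Y_i(P_y)=0$, so $\rho_i^x\rho_i^y=0$. Hence $\chi^*(G)\leq2^{54}\xi_f(G)$.

Conversely, let $(\rho_i^x)$ witness $\chi^*(G)=c$, and let $H$ be the support of $\rho$. The support of $\bigoplus_i\rho_i^x$ in $H^{\oplus c}$ has dimension at least $\dim H$, and adjacent vertices receive orthogonal supports. Passing to subspaces of dimension exactly $\dim H$ shows that $\xi_f(G)\leq c$.

For the capacity bound, it suffices to consider a projective packing $(R_x)$ on $\C^d$ of value $\alpha>1$. Then $G$ is not complete. Let $v$ be the order of $G$. The $s$-fold tensor products of the $R_x$ form a projective packing of $G^{\boxtimes s}$ of value $\alpha^s$, and their ranks take at most $(s+1)^v$ values. So there is a set $U$ of vertices, all with the same rank $r\geq1$, such that $|U|r/d^s\geq\alpha^s/(s+1)^v$. By the first part, the subgraph induced on $U$ has an entangled colouring $(\rho_i^x)$, with state $\rho$, that uses $c\leq2^{54}d^s/r$ colours. Put
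\[
M=\lfloor|U|/c\rfloor\geq2^{-54}\alpha^s(s+1)^{-v}-1,
\]
and take $s$ large enough that $M\geq1$. Fix an injection $\iota\colon[M]\times[c]\to U$, and an independent set $\{w_1,\dots,w_c\}$ of size $c$ in some power $G^{\boxtimes s'}$.

Given a message $(a_1,\dots,a_\ell)\in[M]^\ell$ and colours $i_1,\dots,i_\ell\in[c]$, set $i_0=1$ and $x_t=\iota(a_t,i_{t-1})$. For this message, attach the operator $\bigotimes_t\rho_{i_t}^{x_t}$ to the vertex $(x_1,\dots,x_\ell,w_{i_\ell})$, and attach zero to all vertices not obtained in this way. Summing over $i_\ell,i_{\ell-1},\dots,i_1$ in this order gives $\rho^{\otimes\ell}$ for every message.

Suppose that two such vertices come from different messages and are equal or adjacent. Then $i_\ell=i'_\ell$, and there is a last index $t$ with $x_t\neq x'_t$. At this index $i_t=i'_t$, and $x_t$ is adjacent to $x'_t$, so the two operators have product zero. Thus $\alpha^*(G^{\boxtimes(s\ell+s')})\geq M^\ell$. Letting $\ell\to\infty$ gives $\Theta^*(G)\geq M^{1/s}$, and letting $s\to\infty$ gives $\Theta^*(G)\geq\alpha$.
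\end{proof}

\end{document}
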